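\documentclass[reqno]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\dm}{dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\imag}{Im}
\newcommand{\cx}{{\mathbb{C}}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\csor}{\widehat{\otimes}}
\newcommand{\pss}{\widetilde{W}}
\newcommand{\nn}{\mathsf{N}}
\newcommand{\mm}{\mathsf{M}}
\newcommand{\dd}{\mathcal{D}}
\newcommand{\vv}{\mathcal{V}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The canonical solution on product domains]{The canonical solution of the Cauchy-Riemann equations on product domains in all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the exact range of Sobolev spaces preserved by the canonical solution operator, the $\dbar$-Neumann operator and the Bergman projection on a product domain, for forms of every degree. On $(p,q)$-forms with $q\geq2$, the canonical solution operator is bounded on $W^s$ precisely when $s<2$. The hypothesis on the factors is a regularity property of the resolvent of the complex Laplacian, which we establish for all smoothly bounded pseudoconvex domains of Diederich-Forn\ae ss index one. In particular, index one implies global regularity in the $\dbar$-Neumann problem. For planar factors we also find the exact range of $L^r$-Sobolev spaces.
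\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the boundary regularity of the canonical solution of the $\dbar$-equation on a product $\Omega=\Omega_1\times\dots\times\Omega_m$. Throughout, each $\Omega_j$ is a smoothly bounded, relatively compact domain in a hermitian manifold, and $n=\dim_\cx\Omega$. The $L^2$ norm on a factor may carry a weight smooth up to the boundary, in which case $\Omega$ carries the sum of the weights.

Chakrabarti and Shaw \cite{CS} proved that if $\dbar$ has closed range on each factor, then it has closed range on $\Omega$. The $\dbar$-Neumann operator $\nn$ and the canonical solution operator $K=\dbar^*\nn$ are then defined on $\Omega$. Assuming that the $\dbar$-Neumann operators of the factors preserve all Sobolev spaces, they showed that on $\dbar$-closed $(p,1)$-forms $K$ preserves the partial Sobolev spaces $\pss^l=W^l(\Omega_1)\csor\dots\csor W^l(\Omega_m)$.

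For planar factors and closed $(0,1)$-forms, estimates without loss in the ordinary Sobolev spaces were later obtained by Jin and Yuan \cite{JY} and by Zhang \cite{Z}. Yao and Zhang \cite{YZ} constructed solution operators without loss in all degrees. These results rest on tensor products of operators on the factors, which give the canonical solution only when $q=1$. For $q\geq2$, nothing beyond the $L^2$ estimate appears to be known about $K$. It is noted in \cite{YZ} that even its $L^r$ boundedness on the polydisc is open.

We treat all degrees. Say that a domain $D$ satisfies $(R_s)$ if $\dbar$ has closed range in $L^2_*(D)$, and the operators $\nn$ and $(\Box+\lambda)^{-1}$, $\lambda>0$, preserve $W^s_*(D)$. The subscript $*$ indicates forms of all degrees. Let $B$ be the Bergman projection onto $\ker\dbar$.

\begin{thm}\label{thm-main}
Suppose that $\dbar$ has closed range on each $\Omega_j$, and that at least two factors have nonempty boundary. To each of the following operators on $(p,q)$-forms on $\Omega$ attach the number $s^*$ shown:
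\[
\begin{array}{l|ccc}
 & q=0 & q=1 & q\geq2\\ \hline
K & - & 3 & 2\\
\nn & 5 & 4 & 3\\
\dbar\nn\quad(q<n) & 4 & 3 & 3\\
B\quad(q<n) & \infty & 2 & 2
\end{array}
\]
\begin{itemize}
\item[(i)] If $0\leq s<s^*$ and each $\Omega_j$ satisfies $(R_s)$, the operator is bounded on $W^s(\Omega)$.
\item[(ii)] If $s^*<\infty$, the operator maps some form smooth on $\overline\Omega$ to a form not in $W^{s^*}(\Omega)$. For $K$ with $q\geq2$, the datum can be taken $\dbar$-exact, and its canonical solution is not in $\pss^1$ either.
\end{itemize}
\end{thm}

By (ii), the regularity theorem of \cite{CS} fails for every $q\geq2$ and $l\geq1$, even on the polydisc. The entry $3$ for $K$ refers to data which need not be closed. On closed $(p,1)$-forms there is no restriction on $s$ (see \S\ref{sec-remarks}). Corner singularities of $\nn$ on $(0,1)$-forms were computed earlier by Ehsani \cite{E1,E2}.

The resolvents do not occur in \cite{CS}, but in higher degrees they are unavoidable. If $K$ is bounded on $W^s_*(D\times\Delta)$ for every disc $\Delta$, then all the resolvents on $D$ preserve $W^s_*(D)$ (\S\ref{sec-remarks}). We do not know whether their regularity follows from that of $\nn$. The next result supplies it for a large class of domains.

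\begin{thm}\label{thm-df}
Let $D$ be a smoothly bounded pseudoconvex domain in $\cx^d$, and let $k\geq1$ be an integer. Then $D$ satisfies $(R_s)$ for $0\leq s<k$ in each of these cases:
\begin{itemize}
\item[(a)] there is no weight, and $D$ has a smooth defining function $\rho$ such that $-(-\rho)^\eta$ is plurisubharmonic in $D$ near $bD$, where $\frac{9k}{9k+2}\leq\eta<1$;
\item[(b)] there is no weight, and $\nn$ is compact on $(0,q)$-forms for $q\geq1$;
\item[(c)] the weight is $t\abs{z}^2$, with $t$ large depending on $D$ and $k$.
\end{itemize}
In particular, if $D$ has Diederich-Forn\ae ss index one, then $\nn$, $K$ and $B$ are bounded on $W^s_*(D)$ for all $s\geq0$.
\end{thm}

The Diederich-Forn\ae ss index is the supremum of the exponents $\eta$ for which such a $\rho$ exists. As far as $\nn$ is concerned, (b) and (c) are due to Kohn and Nirenberg \cite{KN} and to Kohn \cite{K1}. The last assertion of the theorem has been a conjecture (see \cite{GS}). It was known under additional bounds on the defining functions \cite{K3,H}, and when the Levi eigenvalues are comparable, by work of Liu and Straube \cite{LS}. Berndtsson and Charpentier \cite{BC} obtained estimates for $s<\eta/2$. We do not claim that the constant in (a) is optimal.

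Convex domains, and more generally domains with a defining function plurisubharmonic on the boundary, have index one \cite{FH}. Domains of finite type satisfy (b) \cite{Ca}. Products of such domains are therefore covered by the following consequence of the two theorems.

\begin{cor}
Let $\Omega$ be a product of $m\geq2$ smoothly bounded pseudoconvex domains in Euclidean spaces, each of which has index one or satisfies (b). Then an operator in Theorem~\ref{thm-main} is bounded on $W^s(\Omega)$, $s\geq0$, if and only if $s<s^*$. For $K$ with $q\geq2$, index greater than $9/10$ suffices. For arbitrary smoothly bounded pseudoconvex factors, the equivalence holds for all finite $s^*$ with the weight $t\abs{z}^2$, $t$ large.
\end{cor}

Our last result answers the question from \cite{YZ} mentioned above. We write $H^{s,r}$ for the Bessel potential spaces, so that $H^{k,r}=W^{k,r}$ for integers $k$.

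\begin{thm}\label{thm-lr}
Let $\Omega$ be a product of $m\geq2$ smoothly bounded planar domains, without weight. Let $2\leq q\leq m$, $1<r<\infty$ and $s\geq0$. Then $K$ is bounded on $(p,q)$-forms in $H^{s,r}(\Omega)$ if and only if $s<1+2/r$.
\end{thm}

The paper is arranged as follows. In \S\ref{sec-factor} we estimate the resolvent on a single factor for large values of the parameter, where no convexity is needed. In \S\ref{sec-product} we combine this with separation of variables to prove Theorem~\ref{thm-main}(i). Part (ii) comes from a compatibility condition at the corners, found in \S\ref{sec-corner}. Theorem~\ref{thm-df} is proved in \S\ref{sec-df}, which depends only on \S\ref{sec-factor}, and Theorem~\ref{thm-lr} in \S\ref{sec-lr}.

\section{The $\dbar$-Neumann problem with a large parameter}\label{sec-factor}

\subsection{Notation}
Let $D$ be a smoothly bounded, relatively compact domain in a hermitian manifold. We write $\norm{\cdot}_s$ for the norm of $W^s_*(D)$, and $P$ for the harmonic projection. For a $(0,1)$-form $c$, let $\iota_c$ be the pointwise adjoint of $c\wedge$.

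The operator $\dd=\dbar+\dbar^*$ is self-adjoint on $\dm(\dbar)\cap\dm(\dbar^*)$, and $\dd^2=\Box$. For real $\mu$,
\begin{equation}\label{eq-energy}
\norm{(\dd+i\mu)u}^2=\norm{\dbar u}^2+\norm{\dbar^*u}^2+\mu^2\norm{u}^2.
\end{equation}
Put $G_\mu=(\dd+i\mu)^{-1}$ for $\mu\neq0$, and let $A=\dbar+\vartheta$ be the differential expression of $\dd$. Let $\vv$ be the space of forms in $\dm(\dd)$ which are smooth on $\overline D$. It is a core for $\dd$ (see \cite[Lemma~4.3.2]{ChS}).

Near $bD$, let $x$ be the distance to the boundary and $e=\dbar x\wedge$. A smooth form lies in $\vv$ exactly when $e^*u=0$ on $bD$. The bundle of forms splits there as $\ker e^*\oplus e(\ker e^*)$, so it has a unitary connection $\nabla$ commuting with $e$ and $e^*$. We extend $\nabla$ to $\overline D$. After parallel transport along the normals,
\[A=(e-e^*)\partial_x+A_x\]
in a collar of $bD$. Here $e-e^*$ is invertible and independent of $x$, and $A_x$ is a smooth family of first order operators on $bD$.

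Fix finitely many generators $X$ of the module of smooth vector fields tangent to $bD$. Let $\abs{u}_k=\sum\norm{\nabla^\beta u}$, the sum being over the products $\nabla^\beta$ of at most $k$ of the operators $\nabla_X$. These products preserve $\vv$. Solving repeatedly for $\partial_x$ gives, for smooth $u$ and $k\geq1$,
\begin{equation}\label{eq-normal}
\norm{u}_k\lesssim\abs{u}_k+\norm{Au}_{k-1}.
\end{equation}

\subsection{Regularity for large $\mu$}
The next lemma is an instance of the regularity theory of symmetric first order systems (compare \cite{R}). We include a proof. Let $X^k=\{u\in\dm(\dd)\colon u,\dd u\in W^k_*(D)\}$, with the graph norm.

\begin{lem}\label{lem-large}
There are increasing numbers $\mu_k\geq1$ such that $G_\mu$ is bounded on $W^k_*(D)$ for $\abs{\mu}\geq\mu_k$. The space $\vv$ is dense in $X^k$. For $k\geq1$, with constants independent of $\mu$,
\begin{align}
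\abs{\mu}\norm{G_\mu f}_k&\lesssim\norm{f}_k+\abs{\mu}\norm{\dd G_\mu f}_{k-1}&&(\abs{\mu}\geq\mu_k),\label{eq-step}\\
\norm{\dbar u}_k+\norm{\dbar^*u}_k&\lesssim\norm{u}_k+\norm{\dd u}_k&&(u\in X^k).\label{eq-split}
\end{align}
\end{lem}

\begin{proof}
For the first assertion we may take $k=2l$, by interpolation. Let $Q=I+\nabla^*\nabla$ on $bD$, and $J_\epsilon=Q^l(I+\epsilon Q)^{-l}$ for $0<\epsilon\leq1$. These operators commute with $e$ and $e^*$.

Since $Q$ has scalar principal symbol, $Z=[Q,A_x]$ has order two. For $F=Q$ and $F=(I+\epsilon Q)^{-1}$, the difference $FA_xF^{-1}-A_x$ equals $ZQ^{-1}$ and $-\epsilon(I+\epsilon Q)^{-1}Z$ respectively. Both are bounded on each Sobolev space of $bD$, uniformly in $\epsilon$. They remain so after conjugation by integer powers of $Q$ and $I+\epsilon Q$. For positive powers of the latter this holds because $\norm{(I+\epsilon Q)^jw}_a\approx\norm{w}_a+\epsilon^j\norm{w}_{a+2j}$, and negative powers follow by duality. Telescoping, we get
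\[\norm{[J_\epsilon,A_x]w}\leq C\norm{J_\epsilon w}\]
with $C$ independent of $\epsilon$ and $x$.

Let $f\in W^k_*(D)$ and $u=G_\mu f$. Let $\chi$ be supported in the collar and equal to $1$ near $bD$. Since $\vv$ is a core, $J_\epsilon\chi u\in\dm(\dd)$, and \eqref{eq-energy} gives
\[\abs{\mu}\norm{J_\epsilon\chi u}\leq\norm{J_\epsilon(\chi f+[A,\chi]u)}+C\norm{J_\epsilon\chi u}.\]
The first term on the right is bounded as $\epsilon\to0$, by interior elliptic regularity. Hence $Q^l\chi u\in L^2$ when $\abs{\mu}>2C$. Solving the equation for $\partial_x(\chi u)$ then yields $u\in W^k_*(D)$. Boundedness follows from the closed graph theorem.

For large $\mu$, therefore, $G_\mu$ is an isomorphism of $W^k_*$ onto $X^k$ which takes smooth forms into $W^{k+1}_*\cap\dm(\dd)$. In the latter space $\vv$ is dense for the $W^{k+1}$ norm. Thus $\vv$ is dense in $X^k$.

Finally let $u\in\vv$, $\mu\in\mathbb R$ and $f=(\dd+i\mu)u$. The commutators of $\nabla^\beta$ with $\dbar$ and $\vartheta$ have order at most $k$. Applying \eqref{eq-energy} to each $\nabla^\beta u$ gives
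\[\abs{\mu}\abs{u}_k+\abs{\dbar u}_k\lesssim\norm{f}_k+\norm{u}_k.\]
With \eqref{eq-normal}, this proves \eqref{eq-step} after increasing $\mu_k$. For \eqref{eq-split}, take $\mu=0$ and apply \eqref{eq-normal} to $\dbar u$, noting that $A\dbar u=\vartheta\dd u$.
\end{proof}

\begin{lem}\label{lem-derived}
Let $s\geq0$. For $u\in\dm(\Box)$,
\[\norm{\dbar u}_s+\norm{\dbar^*u}_s+\norm{\dbar^*\dbar u}_s\lesssim\norm{u}_s+\norm{\Box u}_s.\]
If $\dbar$ has closed range and $\nn$ preserves $W^s_*(D)$, then so do $P$, $K$ and $B$.
\end{lem}

\begin{proof}
Fix a large $\mu$. By Lemma~\ref{lem-large} and interpolation, $G_{\pm\mu}$, $\dbar G_\mu$ and $\dbar^*G_\mu$ are bounded on $W^s_*$. So \eqref{eq-split} holds with $s$ in place of $k$. Now $\dd u=G_{-\mu}(\Box+\mu^2)u-i\mu u$, and the estimate follows on applying \eqref{eq-split} to $u$ and to $\dd u$.

With $R=G_\mu G_{-\mu}$ we have $\mu^{-2}P=R+\mu^2R\nn-\nn$, which settles $P$. For $K$ and $B=I-\dbar^*\dbar\nn$, apply the estimate to $u=\nn f$.
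\end{proof}

\subsection{Dependence on the parameter}
Call a number $a$ \emph{admissible} for $(p,q)$-forms if $0\leq a<\frac12$, or if $q=0$ and $1\leq a<\frac32$. On any bounded Lipschitz domain,
\begin{equation}\label{eq-embed}
\norm{\Box^{a/2}f}\lesssim\norm{f}_a\qquad\text{if $a$ is admissible for $f$.}
\end{equation}
Indeed, $W^1_0\subset\dm(\dd)$ and $[L^2,W^1_0]_a=W^a$ for $a<\frac12$. A $(p,0)$-form $f\in W^1$ lies in $\dm(\dd)$, and the first case applies to $\dd f=\dbar f$.

Fix a self-adjoint operator $\Lambda\geq I$ on $L^2_*(D)$, preserving bidegrees, such that $\dm(\Lambda^s)=W^s_*(D)$ for $0\leq s\leq6$.

\begin{lem}\label{lem-layer}
Let $\sigma$ be admissible for $f$, and let $\sigma+1\leq s\leq5$. Uniformly for $\abs{\mu}\geq\mu_5$,
\[\abs{\mu}\norm{G_\mu f}_s\lesssim\norm{f}_s+\abs{\mu}^{s-\sigma}\norm{f}_\sigma.\]
\end{lem}

\begin{proof}
The right side is equivalent to $\norm{\Lambda^\sigma(\Lambda+\abs{\mu})^{s-\sigma}f}$. By interpolation it is enough to treat integers $s=k$ with $\sigma<k\leq5$.

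Let $\sigma<\frac12$. The spectral theorem and \eqref{eq-embed} give $\norm{\dd G_\mu f}\lesssim\abs{\mu}^{-\sigma}\norm{f}_\sigma$, so the case $k=1$ follows from \eqref{eq-step}. For $k\geq2$, insert $\dd G_\mu f=f-i\mu G_\mu f$ in \eqref{eq-step}. Then use induction and the inequality $\abs{\mu}\norm{f}_{k-1}\lesssim\norm{f}_k+\abs{\mu}^{k-\sigma}\norm{f}_\sigma$.

If $\sigma\geq1$, then $f$ is a $(p,0)$-form and $\dd G_\mu f=G_\mu\dbar f$. Insert this in \eqref{eq-step}, and apply the previous case to $\dbar f$ with exponents $k-1$ and $\sigma-1$.
\end{proof}

\section{Regularity on the product}\label{sec-product}

\subsection{Separation of variables}
Fix $j$, and write $\Omega=D\times D'$ with $D=\Omega_j$. Let $\norm{\cdot}_{(s)}$ be the norm of $W^s_*(D)\csor L^2_*(D')$. We use two standard facts:
\begin{itemize}
\item the norm of $W^s_*(\Omega)$ is equivalent to the sum over $j$ of the norms $\norm{\cdot}_{(s)}$;
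\item $W^{\sigma+a}_*(\Omega)\subset W^\sigma_*(D)\csor W^a_*(D')$ for $\sigma,a\geq0$.
\end{itemize}
Both follow by extending from each factor and using the Fourier transform. The first is the Fubini property exploited in \cite{YZ}. It reduces Theorem~\ref{thm-main}(i) to bounding $\norm{\cdot}_{(s)}$ of the image.

Let $\mm=I\otimes\Box_{D'}^{1/2}$. The Laplacian of $\Omega$ is the closure of $\Box_D\otimes I+I\otimes\Box_{D'}$ (see \cite{C}). On $\dm(\Box)$ we have $\dbar=\dbar_D+\dbar'$ and $\dbar^*=\dbar_D^*+\dbar'^*$. The primed operators act on $D'$, include the usual sign, and anticommute with the unprimed ones. All of them commute with $\mm$, and
\begin{equation}\label{eq-prime}
\norm{\dbar'u}_{(s)}+\norm{\dbar'^*u}_{(s)}\lesssim\norm{\mm u}_{(s)}.
\end{equation}

By the spectral theorem, $L^2_*(D')$ is an $L^2$ space on which $\mm$ multiplies by a function $\mu\geq0$. Forms on $\Omega$ become functions with values in $L^2_*(D)$. In this picture $\nn$ acts as $R_\mu=(\Box_D+\mu^2)^{-1}$ where $\mu>0$, and as $\nn_D$ where $\mu=0$. Estimates on $D$ which are uniform in $\mu$ may therefore be integrated. We split the data according as $\mm\leq\mu_5$ or $\mm>\mu_5$.

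\subsection{The low part of the spectrum}
Since $\dbar$ has closed range on $D'$ by \cite{CS}, the nonzero spectrum of $\mm$ in $[0,\mu_5]$ is compact. By $(R_s)$ and the Neumann series, $R_\mu$ is bounded on $W^s_*(D)$ uniformly on this set. The operators $\nn_D$ and $P_D$ are bounded there as well.

Lemma~\ref{lem-derived} and \eqref{eq-prime} now show that $\nn$, $\dbar\nn$, $K$ and $I-B=\dbar^*\dbar\nn$ are bounded in $\norm{\cdot}_{(s)}$ on the low part. On $(p,0)$-forms we have $B=P_D\csor P_{D'}$ by \cite{CS}, which gives the entry $\infty$. We make no further use of $(R_s)$.

\subsection{The high part of the spectrum}
Let $E$ be the spectral projection of $\mm$ for $(\mu_5,\infty)$. We must show that each operator, composed with $E$, maps $W^s(\Omega)$ boundedly into $W^s_*(D)\csor L^2_*(D')$. By interpolation with $L^2$, we may assume $s^*-1\leq s<s^*$.

Put
\[[u]_s=\norm{\mm u}_{(s)}+\norm{\dbar_Du}_{(s)}+\norm{\dbar_D^*u}_{(s)}.\]
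By \eqref{eq-prime}, this dominates $\norm{\dbar u}_{(s)}+\norm{\dbar^*u}_{(s)}$. On $D$ we have $2i\mu R_\mu=G_{-\mu}-G_\mu$ and $2\dd R_\mu=G_{-\mu}+G_\mu$. Let $g=Eg$ have a fixed bidegree on $D$, let $\sigma$ be admissible for that bidegree, and let $\sigma+1\leq s\leq5$. Lemma~\ref{lem-layer} gives
\begin{align}
[\nn g]_s&\lesssim\norm{\mm^{-1}g}_{(s)}+\norm{\mm^{s-1-\sigma}g}_{(\sigma)},\label{eq-K}\\
\norm{\nn g}_{(s)}&\lesssim\norm{\mm^{-2}g}_{(s)}+\norm{\mm^{s-2-\sigma}g}_{(\sigma)}.\label{eq-N}
\end{align}
The second line is the first applied to $\mm^{-1}g$.

The last terms are controlled by regularity in the variables of $D'$. Let $\tau_0=3$, $\tau_1=2$, and $\tau_q=1$ for $q\geq2$. Consider a component $f$ of a $(p,q)$-form, with fixed bidegrees on $D$ and on $D'$. Every $\tau\in[\tau_q-1,\tau_q)$ can be written as $\sigma+a$, with $\sigma$ admissible on $D$ and $a$ admissible on $D'$. By \eqref{eq-embed},
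\begin{equation}\label{eq-mixed}
\norm{\mm^af}_{(\sigma)}\lesssim\norm{f}_{W^\sigma(D)\csor W^a(D')}\lesssim\norm{f}_{W^{\tau}(\Omega)}.
\end{equation}
Taking $\tau=s-1$ in \eqref{eq-K} bounds $KE$ for $s<\tau_q+1$. Taking $\tau=s-2$ in \eqref{eq-N} bounds $\nn E$ for $s<\tau_q+2$. These are the first two rows of the table.

For the other two rows, let $f\in W^s_{p,q}(\Omega)$. Using the joint spectral measure of $\Lambda$ and $\mm$, write $Ef=f^\sharp+f^\flat$, where $\Lambda>\mm$ on $f^\sharp$ and $\Lambda\leq\mm$ on $f^\flat$.

For $f^\sharp$, apply \eqref{eq-K} to $\mm f^\sharp$ with $\sigma=0$. This gives $[\mm\nn f^\sharp]_s\lesssim\norm{f}_{(s)}$. In view of \eqref{eq-prime}, it bounds $\dbar\nn f^\sharp$. It also bounds the three terms of
\[\dbar^*\dbar\nn f^\sharp=(\dbar_D^*+\dbar'^*)(\dbar_D+\dbar')\nn f^\sharp\]
which contain a prime. The fourth term is bounded by Lemma~\ref{lem-derived}, since $\Box_D\nn f^\sharp=f^\sharp-\mm^2\nn f^\sharp$.

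For $f^\flat$, we use $\dbar\nn f^\flat=\nn\dbar f^\flat$ and $\dbar^*\dbar\nn f^\flat=K\dbar f^\flat$. Let $g$ be a component of $\dbar_Df^\flat$ or of $\dbar'f^\flat=(\dbar'f)^\flat$. In the first case because $\Lambda\leq\mm$ on $f^\flat$, and in the second by \eqref{eq-prime},
\[\norm{\mm^{-1}g}_{(s)}\lesssim\norm{f}_{(s)}.\]
Given $\tau\in[\tau_{q+1}-1,\tau_{q+1})$, choose $\sigma$ and $a$ for $g$ as above. Then
\[\norm{\mm^ag}_{(\sigma)}\lesssim\norm{f}_{W^{\tau+1}(\Omega)}.\]
In the first case, the left side is bounded by $\norm{\mm^a\,\cdot\,}_{(\sigma+1)}$ of a component of $f$ with the same bidegree as $g$ on $D'$, and \eqref{eq-embed} applies. In the second case, apply \eqref{eq-mixed} to $\dbar'f$.

Now \eqref{eq-N} with $\tau=s-2$ bounds $\nn g$ for $s<\tau_{q+1}+2$. For $q\geq1$, \eqref{eq-K} with $\tau=s-1$ bounds $Kg$ for $s<2$. These are the remaining entries, and Theorem~\ref{thm-main}(i) is proved.

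\subsection{Two remarks}\label{sec-remarks}
On closed $(p,1)$-forms, $K$ is a sum of tensor products of canonical solution operators, harmonic projections and identities \cite{CS}. Under $(R_s)$, each of these products is bounded in each norm $\norm{\cdot}_{(s)}$, by Lemma~\ref{lem-derived}. So $K$ is bounded on closed $(p,1)$-forms in $W^s(\Omega)$, however large $s$ is. This is the argument of \cite{Z,YZ}.

Next let $\psi$ be the first eigenform of $\Box$ among $(0,1)$-forms on a disc $\Delta$, with eigenvalue $\lambda$. On $D\times\Delta$,
\[K(f\otimes\psi)=\dbar^*(\Box+\lambda)^{-1}f\otimes\psi\pm(\Box+\lambda)^{-1}f\otimes\dbar^*\psi.\]
The two terms have different degrees on $\Delta$. So if $K$ preserves $W^s_*(D\times\Delta)$, then $(\Box+\lambda)^{-1}$ preserves $W^s_*(D)$. As the radius varies, $\lambda$ takes every positive value.

\section{The obstruction at the corners}\label{sec-corner}

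Suppose that $\Omega_1$ and $\Omega_2$ have nonempty boundary, with defining functions $x_1,x_2$ which are positive inside. Put $\iota_j=\iota_{\dbar x_j}$ and $\Gamma=b\Omega_1\times b\Omega_2\times\Omega_3\times\dots\times\Omega_m$. Write $\dbar=\sum\dbar_j$, where $\dbar_j$ acts on $\Omega_j$.

\begin{lem}\label{lem-corner}
Let $u\in\dm(\dbar^*)$, and suppose that $\dbar u$ is smooth on $\overline\Omega$. If $u\in\pss^1$, or if $u\in H^{1+2/r,r}(\Omega)$ for some $1<r<\infty$, then $\iota_1\iota_2\dbar u=0$ on $\Gamma$.
\end{lem}

\begin{proof}
In the first case put $r=2$. By Green's formula, $\iota_ju$ has zero trace on the face $x_j=0$. Since $\iota_j$ anticommutes with $\dbar_i$ for $i\neq j$,
\[\iota_1\iota_2\dbar u=w_1+w_2,\qquad w_1=\iota_2\dbar_2(\iota_1u),\quad w_2=-\iota_1\sum_{i\neq2}\dbar_i(\iota_2u).\]
In $w_j$ there is no differentiation in the variables of $\Omega_j$. So $w_j$ is an $L^r$ function of the other variables, with values in the forms in $H^{2/r,r}(\Omega_j)$ of zero trace.

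Hardy's inequality states that $w/x_j^t\in L^r$ if $w\in H^{t,r}(\Omega_j)$ has zero trace and $\frac1r<t<1+\frac1r$ (see \cite[\S4.3.2]{T1}). Taking $t=2/r$, we find
\[\int_\Omega\frac{\abs{\iota_1\iota_2\dbar u}^r}{(x_1+x_2)^2}\,dV<\infty.\]
The numerator is continuous, and $(x_1+x_2)^{-2}$ is not integrable near any point of $\Gamma$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}(ii)]
Call a smooth form $g$ \emph{incompatible} if $\iota_1\iota_2\dbar g\not\equiv0$ on $\Gamma$. Such forms exist in each bidegree $(p,q)$ with $1\leq q\leq n-1$. Take $g=x_1\dbar x_2\wedge\psi$, where $\dbar x_1\wedge\dbar x_2\wedge\psi\neq0$ at some point of $\Gamma$.

Let $g$ be incompatible. Lemma~\ref{lem-corner} shows that $K\dbar g$ is in neither $W^2$ nor $\pss^1$. Hence $Bg=g-K\dbar g\notin W^2$, and $\nn\dbar g=\dbar\nn g\notin W^3$. This settles $K$ and $\nn$ for $q\geq2$, and $B$ and $\dbar\nn$ for $q\geq1$.

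The lemma also applies to $g-\dbar Kg=Pg+K\dbar g$, which is therefore not in $W^2$. Thus $Kg\notin W^3$ and $\nn g\notin W^4$, which settles $q=1$.

Finally let $h=x_1x_2\psi$, with $\psi$ a $(p,0)$-form as above. Then $g=\dbar_2h$ is incompatible. Since $\nn$ preserves the bidegree on each factor, $\nn g$ is a component of $\nn\dbar h=\dbar\nn h$. So $\dbar\nn h\notin W^4$ and $\nn h\notin W^5$.
\end{proof}

\section{The resolvent on pseudoconvex factors}\label{sec-df}

We now prove Theorem~\ref{thm-df}. The framework is the vector field method of Boas and Straube \cite{BS1,BS2}, in which the difficulty is a top order commutator governed by the D'Angelo form $\alpha$. We absorb this commutator into a twisted $\dbar$-operator, acting on test forms, whose curvature is positive. The way curvature is then used resembles \cite{BC}.

It suffices to consider $(0,q)$-forms. Vector fields act on forms coefficientwise.

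\subsection{The D'Angelo form}
Let $\rho$ be a defining function of $D$, with derivatives denoted by subscripts. Put $H(X,Y)=\sum\rho_{j\bar l}X_j\overline{Y_l}$. Choose a smooth $(1,0)$ field $\xi$ on $\overline D$ with $\xi\rho=1$ near $bD$, and set
\[\alpha=\sum_la_l\,d\bar z_l,\qquad a_l=\sum_j\rho_{j\bar l}\xi_j,\qquad\Theta(L)=2\re\sum_{j,l}\frac{\partial a_l}{\partial z_j}L_j\overline{L_l}.\]
Let $\mathcal N_z$ be the null space of the Levi form at $z\in bD$. Part (i) of the next lemma is due to Boas and Straube \cite{BS2}, and part (ii) to Liu \cite{L} and Yum \cite{Y}. We give the computations to fix the signs.

\begin{lem}\label{lem-alpha}
Let $L,L'\in\mathcal N_z$.
\begin{itemize}
\item[(i)] $\dbar\alpha(\overline L,\overline{L'})=0$.
\item[(ii)] If $-(-\rho)^\eta$ is plurisubharmonic near $bD$, then $-\Theta(L)\geq\frac{2\eta}{1-\eta}\abs{\alpha(\overline L)}^2$.
\end{itemize}
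\end{lem}

\begin{proof}
For every $(1,0)$ vector $X$ at $z$ we have
\begin{equation}\label{eq-null}
H(X,L)=\partial\rho(X)\,\alpha(\overline L).
\end{equation}
Differentiating $\xi\rho=1$ gives $\partial\rho(\overline L\xi)=-\alpha(\overline L)$. Hence $\dbar\alpha(\overline L,\overline{L'})=H(\overline L\xi,L')-H(\overline{L'}\xi,L)=0$.

For (ii), extend $L$ to a $(1,0)$ field with $L\rho=0$. Differentiating this identity and $\xi\rho=1$ gives $\partial\rho(\xi L)=\partial\rho(L\xi)$ and $\partial\rho(\overline\xi L)=-\overline{\alpha(\overline L)}$. By \eqref{eq-null}, at $z$,
\begin{align*}
\sum\frac{\partial a_l}{\partial z_j}L_j\overline{L_l}&=\xi\bigl(H(L,L)\bigr)-H(\xi L,L)-H(L,\overline\xi L)+H(L\xi,L)\\
&=\xi\bigl(H(L,L)\bigr)+\abs{\alpha(\overline L)}^2.
\end{align*}
So $\Theta(L)=2\nu(H(L,L))+2\abs{\alpha(\overline L)}^2$, where $\nu=\re\xi$.

The hypothesis says that $H(X,X)+(1-\eta)\abs{X\rho}^2/(-\rho)\geq0$ in $D$ near $bD$. Take $X=L-w\rho\,\xi$ with $w\in\cx$, divide by $-\rho$, and approach $z$ along the flow of $\nu$. We obtain
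\[-\nu\bigl(H(L,L)\bigr)+2\re\bigl(w\,\alpha(\overline L)\bigr)+(1-\eta)\abs{w}^2\geq0.\]
Minimizing over $w$ gives $-\nu(H(L,L))\geq\abs{\alpha(\overline L)}^2/(1-\eta)$, and (ii) follows.
\end{proof}

Let $\varphi$ be the weight. In case (a) by the lemma, and in case (c) for any $\rho$ and large $t$, we have
\begin{equation}\label{eq-curv}
\sum\varphi_{j\bar l}L_j\overline{L_l}-k\Theta(L)\geq9k^2\abs{\alpha(\overline L)}^2\qquad(z\in bD,\ L\in\mathcal N_z).
\end{equation}

\subsection{The twisted operator}
From now on $\dd$ and all norms are unweighted, and $\norm{\phi}_\dd=\norm{\phi}+\norm{\dd\phi}$. For a smooth $(0,1)$-form $c$, put $\dbar_c=\dbar+c\wedge$ and $\dd_c=\dd+c\wedge+\iota_c$. The operator $\dd_c$ is self-adjoint on $\dm(\dd)$. Multiplication by $e^{-\varphi/2}$ transforms the weighted operator into $\dd_b$, where $b=\frac12\dbar\varphi$. Let
\[\mathcal E=\dd_{b-k\alpha}.\]

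For $\phi\in\vv$ and an increasing multi-index $J$, let $\phi^J$ be the vector $(\phi_{jJ})_j$. The Kohn-Morrey identity (see \cite[Proposition~4.3.1]{ChS}) takes the form
\begin{multline}\label{eq-km}
\norm{\dbar_c\phi}^2+\norm{\dbar_c^*\phi}^2=\sum_l\norm{\Bigl(\frac{\partial}{\partial\bar z_l}+c_l\Bigr)\phi}^2+\sum_J\int_{bD}H(\phi^J,\phi^J)\frac{dS}{\abs{\nabla\rho}}\\
+\sum_{J,j,l}\int_D\Bigl(\frac{\partial c_l}{\partial z_j}+\frac{\partial\overline{c_j}}{\partial\bar z_l}\Bigr)\phi_{jJ}\overline{\phi_{lJ}}.
\end{multline}
The usual proof applies, and does not require $\dbar c=0$. The last coefficient is the commutator of $\partial/\partial z_j-\overline{c_j}$ with $\partial/\partial\bar z_l+c_l$.

\begin{lem}\label{lem-twist}
In each case of Theorem~\ref{thm-df} there is a compact operator $\mathcal W$, from $\dm(\dd)$ with the graph norm to an $L^2$ space, such that for every $\epsilon>0$,
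\[3k\norm{\iota_\alpha\phi}\leq\norm{\mathcal E\phi}+\epsilon\norm{\phi}+C_\epsilon\norm{\mathcal W\phi},\qquad\phi\in\dm(\dd).\]
\end{lem}

\begin{proof}
In case (b) take $\mathcal W=\iota_\alpha$, which vanishes on functions and is compact on the other degrees.

Otherwise \eqref{eq-curv} holds. Let $\mathcal W\phi$ be the list consisting of the coefficients of $\rho\phi$ and the functions $\partial\rho(\phi^J)$ and $H(\phi^J,Y)$. Here $Y$ runs over finitely many smooth $(1,0)$ fields which span the complex tangent space at each point of $bD$.

These entries are among Kohn's subelliptic multipliers \cite{K2}. Indeed, let $\phi\in\vv$ and let $w$ be one of them. By \eqref{eq-km} with $c=0$, and the Cauchy-Schwarz inequality for the Levi form, $\norm{\dbar w}+\norm{w}_{L^2(bD)}\lesssim\norm{\phi}_\dd$. The estimate for the Dirichlet problem then gives
\[\norm{w}_{1/2}\lesssim\norm{\Delta w}_{-1}+\norm{w}_{L^2(bD)}\lesssim\norm{\phi}_\dd.\]
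So $\mathcal W$ is compact.

With $c=b-k\alpha$ we have $\dbar_c^2=-k\,\dbar\alpha\wedge$. Expanding $\norm{\mathcal E\phi}^2$, and using \eqref{eq-km} and pseudoconvexity, we get $\norm{\mathcal E\phi}^2\geq\int_D\mathcal Q(\phi)$, where
\[\mathcal Q(\phi)=\sum_J\Bigl(\sum_{j,l}\varphi_{j\bar l}\phi_{jJ}\overline{\phi_{lJ}}-k\Theta(\phi^J)\Bigr)-2k\re\langle\dbar\alpha\wedge\phi,\phi\rangle.\]

Suppose that $\phi\neq0$ is a form at a point $z\in\overline D$, and that $\mathcal W\phi=0$. Then $z\in bD$, and every $\phi^J$ lies in $\mathcal N_z$. Each skew tensor $(\phi_{jlJ})_{j,l}$ thus belongs to $\Lambda^2\mathcal N_z$, so the last term of $\mathcal Q$ vanishes by Lemma~\ref{lem-alpha}(i). By \eqref{eq-curv}, $\mathcal Q(\phi)\geq9k^2\abs{\iota_\alpha\phi}^2$.

As in \cite{LS}, we now use compactness of the unit sphere bundle over $\overline D$. It gives the pointwise inequality
\[9k^2\abs{\iota_\alpha\phi}^2\leq\mathcal Q(\phi)+\epsilon^2\abs{\phi}^2+C_\epsilon^2\abs{\mathcal W\phi}^2\]
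for all $\phi$. Integration proves the lemma on $\vv$, and hence on $\dm(\dd)$.
\end{proof}

\subsection{The a priori estimate}
Let $\Sigma=\{\zeta\neq0\colon\abs{\imag\zeta}\geq\abs{\re\zeta}\}$.

\begin{lem}\label{lem-apriori}
For each $\zeta\in\Sigma$ and all $u\in\vv$, we have $\norm{u}_k\leq C_\zeta\norm{(\dd_b-\zeta)u}_k$.
\end{lem}

\begin{proof}
Put $f=(\dd_b-\zeta)u$ and $\mathcal A=\norm{f}_k+\norm{u}_{k-1}$. Let $T=\xi-\overline\xi$ and $v=T^ku$. The field $T$ is tangential, and its formal adjoint $T^*$ differs from $T$ by a function.

Every vector field $X$ can be written as $\partial\rho(X)T+Y+\overline Z$. Here and below, $Y$ denotes a tangential field of type $(1,0)$, and $\overline Z$ a field of type $(0,1)$. In particular, differentiating $\xi\rho=1$ gives
\begin{equation}\label{eq-comm}
\Bigl[\frac{\partial}{\partial\bar z_l},T\Bigr]=-a_lT+Y_l+\overline Z_l.
\end{equation}
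We use the estimates of \cite[Lemma~5.6]{S}. Combined with \eqref{eq-split}, they read
\[\norm{\overline Zu}_{k-1}\lesssim\norm{\dd u}_{k-1}+\norm{u}_{k-1},\qquad\norm{Yu}_{k-1}^2\lesssim\norm{\dd u}_{k-1}^2+\norm{u}_{k-1}\norm{u}_k.\]
Thus $\norm{\overline Zu}_{k-1}\lesssim\mathcal A$, and together with \eqref{eq-normal} we get
\begin{equation}\label{eq-onlyT}
\norm{u}_k\lesssim\norm{v}+\mathcal A.
\end{equation}

Let $\phi\in\vv$, and write $\equiv$ for equality up to $O(\mathcal A\norm{\phi}_\dd)$. By \eqref{eq-km}, $\norm{\overline Z\phi}\lesssim\norm{\phi}_\dd$. The four pairings
\[(\overline ZT^{k-1}u,\phi),\quad(T^{k-1}u,\overline Z\phi),\quad(YT^{k-1}u,\phi),\quad(T^{k-1}u,Y\phi)\]
are therefore $\equiv0$. The last two reduce to the first two on integrating by parts. Similarly, $(T^iu,X\phi)\equiv0$ for $i\leq k-2$ and any first order operator $X$. The same holds with smooth matrix coefficients inserted.

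The operator $[\dbar,T^k]-k[\dbar,T]T^{k-1}$ has order at most $k-1$. So \eqref{eq-comm} gives
\[(v,\dbar^*\phi)=(\dbar T^ku,\phi)\equiv(T^k\dbar u,\phi)-k(v,\iota_\alpha\phi).\]
Next, $[\dbar,T^{*k}]=kT^{*(k-1)}[\dbar,T^*]+\sum_{i\leq k-2}T^{*i}X_i$, with each $X_i$ of first order. Since $u\in\dm(\dbar^*)$,
\begin{align*}
(v,\dbar\phi)&=(u,\dbar T^{*k}\phi)-(u,[\dbar,T^{*k}]\phi)\\
&\equiv(T^k\dbar^*u,\phi)-k(T^{k-1}u,[\dbar,T]\phi)\\
&\equiv(T^k\dbar^*u,\phi)+k(v,\alpha\wedge\phi).
\end{align*}
The terms of order zero in $\dd_b-\zeta$ commute with $T^k$ up to operators of order $k-1$. Adding the two formulas, we arrive at
\begin{equation}\label{eq-dual}
\bigl(v,(\mathcal E-\overline\zeta)\phi\bigr)+2k(v,\iota_\alpha\phi)\equiv(T^kf,\phi)\equiv0.
\end{equation}
Since $\vv$ is a core, this holds for all $\phi\in\dm(\dd)$.

Now take $\phi=(\mathcal E-\overline\zeta)^{-1}v$. As $\mathcal E$ is self-adjoint and $\zeta\in\Sigma$,
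\[\norm{\mathcal E\phi}\leq\frac{\abs{\zeta}}{\abs{\imag\zeta}}\norm{v}\leq\sqrt2\,\norm{v},\qquad\norm{\phi}_\dd\lesssim\norm{v}.\]
The map $v\mapsto\mathcal W\phi$ is compact on $L^2$. Hence, for every $\delta>0$,
\[\norm{\mathcal W\phi}\leq\delta\norm{v}+C_\delta\norm{v}_{-1},\]
and $\norm{v}_{-1}\lesssim\norm{u}_{k-1}$. Since $2\sqrt2/3<1$, Lemma~\ref{lem-twist} with small $\epsilon$ and $\delta$ gives
\[2k\norm{\iota_\alpha\phi}\leq\theta\norm{v}+C\mathcal A\qquad\text{for some }\theta<1.\]
Then \eqref{eq-dual} yields $\norm{v}^2\leq\theta\norm{v}^2+C\mathcal A\norm{v}$. By \eqref{eq-onlyT}, $\norm{u}_k\lesssim\norm{f}_k+\norm{u}_{k-1}$. To finish, interpolate the last term between $\norm{u}_k$ and $\norm{u}\leq\norm{f}/\abs{\imag\zeta}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-df}}
By Lemma~\ref{lem-large}, the estimate of Lemma~\ref{lem-apriori} extends to $X^k$. So $\dd_b-\zeta\colon X^k\to W^k_*(D)$ is injective with closed range for every $\zeta\in\Sigma$. Its index is constant on each of the two components of $\Sigma$. By Lemma~\ref{lem-large} it is invertible at $\zeta=\pm i\mu$ for large $\mu$, and hence it is invertible throughout $\Sigma$.

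We return to the weighted Laplacian $\Box$. If $\re\lambda\geq0$ and $\lambda\neq0$, then $\lambda=-\zeta^2$ with $\pm\zeta\in\Sigma$. So $(\Box+\lambda)^{-1}$ is bounded on $W^k_*(D)$, and by interpolation on $W^s_*(D)$ for $s\leq k$.

It remains to treat $\nn$. Let $S=(I+\Box)^{-1}$. For $\abs{w}>1$,
\[(w-S)^{-1}=w^{-1}I+w^{-2}(\Box+1-w^{-1})^{-1},\]
and $\re(1-w^{-1})>0$. Therefore $S$ has spectral radius at most $1$ on $W^k_*(D)$.

On a bounded pseudoconvex domain $\dbar$ has closed range, so $S^l\to P$ geometrically in the operator norm of $L^2$. By interpolation, $S^{l+1}-S^l$ tends to zero geometrically in the operator norm of $W^s_*(D)$ for $s<k$. The same is then true of $S^l-P$. Consequently
\[\nn=\sum_{l\geq1}(S^l-P)\]
is bounded on $W^s_*(D)$. This proves $(R_s)$. If the index is one, (a) applies for every $k$, and the assertions about $K$ and $B$ follow from Lemma~\ref{lem-derived}.\qed

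\section{Products of planar domains}\label{sec-lr}

We prove Theorem~\ref{thm-lr}. Necessity follows from Lemma~\ref{lem-corner}, applied to $K\dbar g$ with $g$ incompatible. For sufficiency we use the heat semigroup in place of the spectral theorem. Write $\norm{\cdot}_{s,r}$ for the norm of $H^{s,r}$.

\subsection{One factor}
On a smoothly bounded planar domain, the restriction $\mathsf L$ of $\Box$ to $(p,1)$-forms is a multiple of the Dirichlet Laplacian. We use the following classical facts \cite{Se,T1,JK}:
\begin{itemize}
\item $e^{-t\mathsf L}$ is an analytic, exponentially decaying semigroup on $L^r$;
\item $\dm(\mathsf L^{a/2})\subset H^{a,r}$ for $a\geq0$; it equals $H^{a,r}$ for $a<1/r$, and the subspace with zero trace for $1/r<a\leq2$;
\item $\mathsf L^{-1}$ maps $H^{a-1,r}$ to $H^{a+1,r}$ for $a\geq0$.
\end{itemize}
Let $h(t)=e^{-t\Box}$. On $(p,0)$-forms,
\[h(t)=P+\dbar^*e^{-t\mathsf L}\mathsf L^{-1}\dbar\qquad(t\geq0).\]
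Thus $P$ and $K$ are bounded on $H^{s,r}$ for $s\geq0$. Also $\mathsf L^{-1}\dbar$ maps $H^{\sigma,r}$ into $\dm(\mathsf L^{(1+\sigma)/2})$ for $0\leq\sigma<1/r$. For such $\sigma$, the standard bounds for analytic semigroups give, in both degrees,
\begin{align}
\norm{(h(t)-P)f}_{s,r}&\lesssim e^{-ct}t^{-(s-\sigma)/2}\norm{f}_{\sigma,r}&&(s\geq\sigma),\label{eq-h1}\\
\norm{\dbar^*h(t)f}_{s,r}&\lesssim e^{-ct}t^{-(s+1-\sigma)/2}\norm{f}_{\sigma,r}&&(s\geq0),\label{eq-h2}\\
\norm{(h(t)-I)f}_{0,r}&\lesssim t^{\sigma/2}\norm{f}_{\sigma,r}.\label{eq-h3}
\end{align}
In particular, $h(t)$ is uniformly bounded on $L^r$.

\subsection{The product}
Let $h_i(t)$ act on the $i$-th factor. On $L^2_*(\Omega)$,
\begin{equation}\label{eq-heat}
K=\sum_{i=1}^m\int_0^\infty\dbar_i^*h_1(t)\cdots h_m(t)\,dt.
\end{equation}
Given $0\leq s<1+2/r$, choose $\sigma\in[0,1/r)$ with $s-1<2\sigma\leq s$. By the Fubini property of $H^{s,r}$ (see \cite[\S2.5.13]{T2}) and symmetry, it suffices to estimate $Kf$ in $\mathcal X=L^r(\Omega_2\times\dots\times\Omega_m;H^{s,r}(\Omega_1))$.

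Consider a tensor product of operators which maps $H^{\sigma,r}$ to $H^{s,r}$ on $\Omega_1$, maps $H^{\sigma,r}$ to $L^r$ on one other factor $\Omega_l$, and maps $L^r$ to $L^r$ on the rest. It maps $H^{2\sigma,r}(\Omega)$ to $\mathcal X$, with norm bounded by a constant times the product of the norms. To see this, use extension operators and Bessel potentials to turn each operator into one on $L^r(\cx)$. Then note that $\langle y_1\rangle^\sigma\langle y_l\rangle^\sigma\langle y\rangle^{-2\sigma}$ is an $L^r$ Fourier multiplier, by the Marcinkiewicz theorem.

In a term of \eqref{eq-heat} with $i\neq1$, write $h_1=P_1+(h_1-P_1)$. By \eqref{eq-h1} and \eqref{eq-h2}, the integrand applied to $f$ has norm in $\mathcal X$ at most
\[Ce^{-ct}\bigl(t^{-1/2}+t^{-(s+1-2\sigma)/2}\bigr)\norm{f}_{s,r}.\]

In the term with $i=1$, write
\[h_2\cdots h_m=I+\sum_{l\geq2}h_2\cdots h_{l-1}(h_l-I).\]
The identity contributes the canonical solution operator of $\Omega_1$, which is bounded on $\mathcal X$. By \eqref{eq-h2} and \eqref{eq-h3}, the other integrands have norm at most $Ce^{-ct}t^{-(s+1-2\sigma)/2}\norm{f}_{s,r}$.

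All these bounds are integrable in $t$, because $s-1<2\sigma$. This proves Theorem~\ref{thm-lr}.\qed

\end{document}
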